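\documentclass[10pt]{amsart}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{otherth}{\bf Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}
\newtheorem{otherl}[otherth]{\bf Lemma}

\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Bn{\mathbb{B}_n}
\def\e{\varepsilon}
\def\p{\varphi}
\def\be{\mathbf{e}}
\def\OD{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[The corona constant and the problem of ideals]
{The exact bound in Carleson's corona theorem, the problem of ideals, and Toeplitz operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The best bound in Carleson's corona theorem is computed exactly, for every lower bound $\delta$ of the data and every number of functions. It is asymptotic to $2e\,\delta^{-2}\log(1/\delta)$, which settles the problem of its order of growth. The same method solves the problem of ideals of $H^\infty$ and gives the order of growth in the matrix corona theorem. The results are applied to Toeplitz operators on Hardy and weighted Bergman spaces, and to Hankel operators.
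\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the open unit disk, $\T$ its boundary, and $d\sigma$ the normalized arc length on $\T$. Let $2\le m\le\infty$, with the convention that $\C^\infty=\ell^2$. For $x,\xi\in\C^m$ we put
$$
x\cdot\xi=\sum_j x_j\xi_j,\qquad \langle \xi,x\rangle=\xi\cdot\bar x,\qquad |x|=\sqrt{\langle x,x\rangle}.
$$
The space of bounded holomorphic maps from $\D$ to $\C^m$ is denoted by $H^\infty(\C^m)$. For $0<\delta<1$, let $C_m(\delta)$ be the least constant such that, for every $f\in H^\infty(\C^m)$ with $\delta\le|f|\le1$ on $\D$, there is $g\in H^\infty(\C^m)$ with
$$
f\cdot g=1\qquad\text{and}\qquad |g|\le C_m(\delta)\quad\text{on }\D .
$$

Carleson measures are now a standard tool for estimating operators on spaces of holomorphic functions. For instance, Pau and Zhao \cite{PZ} used them to find the norms, up to constants, of Toeplitz operators between weighted Bergman spaces. We return here to the problem for which these measures were created \cite{Car0,Car1}, and ask whether the estimates that they give for it are the right ones.

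Carleson's corona theorem \cite{Car1} says that $C_m(\delta)$ is finite for finite $m$. After Wolff's proof (see \cite[Chapter VIII]{Gar}), bounds independent of $m$ were found by Rosenblum \cite{Ros}, Tolokonnikov \cite{Tol} and Uchiyama \cite{Uch}. To our knowledge, the best estimates available for small $\delta$ are
\begin{equation}\label{known}
\frac1{\delta^2}\log\log\frac1\delta\ \lesssim\ C_m(\delta)\ \lesssim\ \frac1{\delta^2}\log\frac1\delta .
\end{equation}
The upper one is Uchiyama's, from 1980; see \cite{Trent,TW} for explicit constants. Its logarithm is the bound for the Carleson norm of the measure $\log(1/|z|)\,\Delta\log|f|\,dA$. The lower one is due to Treil \cite{T02}, who improved Tolokonnikov's lower bound of order $\delta^{-2}$. Our first result closes the gap in \eqref{known} by computing $C_m(\delta)$.

\begin{thm}\label{corona}
Let $0<\delta<1$, and let $\theta>1$ be the solution of
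\begin{equation}\label{theta}
\cosh\theta+\frac{\sinh\theta}{\theta}=\frac{e}{\delta^2}.
\end{equation}
Then, for every $2\le m\le\infty$,
$$
C_m(\delta)=C(\delta):=\sqrt{\theta^2\cosh^2\theta-\sinh^2\theta}.
$$
In particular,
$$
C_m(\delta)\sim\frac{2e}{\delta^2}\log\frac1\delta\qquad\text{as }\delta\to0 .
$$
\end{thm}

The left side of \eqref{theta} is increasing and equals $e$ at $\theta=1$, so $\theta$ is well defined. The asymptotic formula follows from $\cosh\theta\sim e\delta^{-2}$ and $\theta\sim2\log(1/\delta)$.

The qualitative counterpart of this question is the \emph{problem of ideals}. Call a nondecreasing function $\p:[0,1]\to[0,\infty)$ \emph{$m$-admissible} if, whenever $f\in H^\infty(\C^m)$ and $h\in H^\infty$ satisfy
$$
|f|\le1\qquad\text{and}\qquad |h|\le\p(|f|)\quad\text{on }\D,
$$
there is $g\in H^\infty(\C^m)$ with $f\cdot g=h$. The problem, as stated in \cite{T07}, is to describe all such $\p$. Rao \cite{Rao} showed that $\p(t)=t$ is not admissible, and Treil \cite{T02}, answering a question of Wolff, showed the same for $\p(t)=t^2$. Sufficient conditions were given by Wolff, Tolokonnikov \cite{Tol}, Cegrell \cite{Ceg}, Lin \cite{Lin}, Pau \cite{Pau} and Treil \cite{T07}. We obtain the complete answer.

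\begin{thm}\label{ideals}
Let $\p:[0,1]\to[0,\infty)$ be nondecreasing, let $2\le m\le\infty$, and put
$$
\p^*(t)=\sup_{0<r\le t}\frac{\p(r)}{r^2}.
$$
Then the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\p$ is $m$-admissible.
\item[(ii)] $\displaystyle\int_0^1\p^*(t)\,\frac{dt}{t}<\infty$.
\end{itemize}
\end{thm}

That (ii) implies (i) is the theorem of \cite{T07}; the new part is the converse. For example, if $a\ge0$, then $t^2(\log(e/t))^{-a}$ is admissible only when $a>1$.

The method also applies to matrices. For $1\le d<m\le\infty$, let $C_{d,m}(\delta)$ be the least constant such that every holomorphic $d\times m$ matrix function $F$ with $\delta^2I\le FF^*\le I$ on $\D$ has a holomorphic right inverse of operator norm at most $C_{d,m}(\delta)$. Trent \cite{Trent} gave an upper bound of order $\delta^{-d-1}\log(1/\delta)$, and Treil \cite{T04} a lower bound of order $\delta^{-d}$.

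\begin{thm}\label{matrix}
For $1\le d<m\le\infty$ and $0<\delta<1$,
$$
C_{d,m}(\delta)\ge\delta^{1-d}\sqrt{C(\delta)^2-1}.
$$
Consequently, for each fixed $d$, one has $C_{d,m}(\delta)\asymp\delta^{-d-1}\log(1/\delta)$ as $\delta\to0$.
\end{thm}

\noindent\emph{Remark:}
We show that a bound holds in the corona theorem exactly when a certain function of two vectors has a finite plurisubharmonic minorant. By symmetry, this comes down to an ordinary differential inequality, which can be integrated. The principle that sharp inequalities correspond to special functions of this kind is due to Cole (see \cite{Gam}) and, for martingales, to Burkholder \cite{Bur}; see also \cite{HV}. For $m=2$, our upper estimate is a dual form of the proofs of the corona theorem by Berndtsson and Ransford \cite{BR} and S{\l}odkowski \cite{Sl}, with an optimal choice of the analytic multifunction. The lower estimates use Poletsky's theorem on analytic disks, so they do not give explicit examples.

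\medskip
Section 2 collects the known results that we use. Theorems \ref{corona} and \ref{matrix} are proved in Section 3, and Theorem \ref{ideals} in Section 4. Section 5 contains applications to Toeplitz operators on the disk and on the unit ball, and the best constant in the reproducing kernel test for Hankel operators.

We write $A\lesssim B$ when $A$ is at most a constant multiple of $B$, and $A\asymp B$ when also $B\lesssim A$. We write $A\sim B$ when $A/B\to1$.

\section{Preliminaries}

For an open set $\Omega\subset\C^N$, let $\OD(\overline\D,\Omega)$ be the set of maps that are holomorphic near $\overline\D$ and send $\overline\D$ into $\Omega$. The \emph{envelope} of a continuous function $u:\Omega\to\R$ is
$$
\widehat u(p)=\inf\left\{\int_{\T}u\circ F\,d\sigma:\ F\in\OD(\overline\D,\Omega),\ F(0)=p\right\}.
$$
Constant maps show that $\widehat u\le u$. The following theorem is due to Poletsky \cite{Pol1,Pol2}; see also \cite{BS,LS}.

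\begin{otherth}\label{TA}
If $\widehat u>-\infty$ on $\Omega$, then $\widehat u$ is plurisubharmonic on $\Omega$.
\end{otherth}

We also use the standard fact that a continuous function on a domain is plurisubharmonic if it is so outside a proper analytic subset (see \cite[Section 2.9]{Kl}).

Next we state the main theorem of \cite{T07}.

\begin{otherth}\label{TB}
Let $\psi:[0,\infty)\to[0,\infty)$ be bounded, nonincreasing and integrable. If $f\in H^\infty(\C^m)$, $m\le\infty$, and $h\in H^\infty$ satisfy $|f|\le1$ and $|h|\le|f|^2\psi(\log|f|^{-2})$ on $\D$, then $h=f\cdot g$ for some $g\in H^\infty(\C^m)$.
\end{otherth}

The upper bound for matrices is from \cite{Trent} and \cite{TW}.

\begin{otherth}\label{TC}
For $\delta^2\le1/e$ one has $C_{d,m}(\delta)\lesssim d\,\delta^{-d-1}\log(1/\delta)$, with an absolute constant.
\end{otherth}

The rest of this section is needed only in Section \ref{hankel-sec}. Let $P$ denote the Poisson integral and $dA$ the area measure. For a scalar or vector valued $b\in H^2$,
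\begin{equation}\label{green}
P[|b|^2](z)-|b(z)|^2=\frac2\pi\int_{\D}|b'(w)|^2\log\left|\frac{1-\bar zw}{z-w}\right|dA(w).
\end{equation}
The supremum of this quantity over $z\in\D$ is the square of the \emph{Garsia norm} $\|b\|_G$. The \emph{Carleson norm} of a positive measure $\mu$ on $\D$ is the supremum of $\mu(Q)/\ell(Q)$ over all Carleson squares $Q$, where $\ell(Q)$ is the side length. The Carleson norm of $|b'|^2\log(1/|z|)\,dA$ is at most an absolute constant times $\|b\|_G^2$. These facts are in \cite[Chapter VI]{Gar}, and Wolff's lemma below is in \cite[Section VIII.1]{Gar}.

\begin{otherl}\label{LD}
Let $\omega$ be smooth on $\overline\D$. Let $B_1$ and $B_2$ be the Carleson norms of
$$
|\omega|^2\log(1/|z|)\,dA\qquad\text{and}\qquad|\partial\omega|\log(1/|z|)\,dA .
$$
Then there is $v$, continuous on $\overline\D$ and smooth on $\D$, with $\bar\partial v=\omega$ on $\D$ and $|v|\lesssim\sqrt{B_1}+B_2$ on $\T$.
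\end{otherl}

\section{Proofs}

Let $2\le m<\infty$. For $x,\xi\in\C^m$ with $x\ne0$, let $\xi^\perp$ be the component of $\xi$ orthogonal to $x$, and put
$$
|x\wedge\xi|=\Big(\sum_{i<j}|x_i\xi_j-x_j\xi_i|^2\Big)^{1/2}=|x|\,|\xi^\perp| .
$$
The solutions of $x\cdot g=1$ are the vectors $g=\bar x/|x|^2+g_0$ with $x\cdot g_0=0$. For them, $|g|^2=|x|^{-2}+|g_0|^2$ and $\xi\cdot g_0=\xi^\perp\cdot g_0$. Hence, for $c\ge0$,
\begin{equation}\label{support}
\max\big\{\re(\xi\cdot g):\ x\cdot g=1,\ |x|^2|g|^2\le1+c^2\big\}
=\frac{\re\langle\xi,x\rangle+c\,|x\wedge\xi|}{|x|^2}.
\end{equation}

For an open interval $J$, let
$$
\Omega_J=\big\{(x,\xi)\in\C^m\times\C^m:\ x\ne0,\ \log|x|^2\in J\big\}.
$$
To a function $y:J\to\R$ we associate
$$
U_y(x,\xi)=\frac{\re\langle\xi,x\rangle+y(\log|x|^2)\,|x\wedge\xi|}{|x|^2},\qquad(x,\xi)\in\Omega_J .
$$
For all unitary $V$, all $t>0$ and all $k\in\C$, the function $U=U_y$ satisfies
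\begin{equation}\label{sym}
\begin{gathered}
U(Vx,V\xi)=U(x,\xi),\qquad U(x,t\xi)=t\,U(x,\xi),\\
U(x,\xi+kx)=U(x,\xi)+\re k .
\end{gathered}
\end{equation}
Conversely, every $U:\Omega_J\to\R$ satisfying \eqref{sym} equals $U_y$ with
\begin{equation}\label{profile}
y(s)=U(e^{s/2}\be_1,e^{s/2}\be_2),
\end{equation}
where $\be_j$ are the standard basis vectors. Indeed, $\xi=kx+\xi^\perp$ with $k=\langle\xi,x\rangle/|x|^2$, and some unitary map sends $x$ to $|x|\be_1$ and $\xi^\perp$ to $|\xi^\perp|\be_2$.

We begin by deciding when $U_y$ is plurisubharmonic.

\begin{lemma}\label{levi}
Let $y\in C^2(J)$. Then $U_y$ is plurisubharmonic on $\Omega_J$ if and only if the matrix
$$
M=\begin{pmatrix} y&1&y'\\ 1&y'-y&0\\ y'&0&y''\end{pmatrix}
$$
is positive semidefinite at every point of $J$.
\end{lemma}

\begin{proof}
The function $U_y$ is continuous, and it is of class $C^2$ outside the analytic set $\{|x\wedge\xi|=0\}$. So we have to compute its Levi form outside this set. By \eqref{sym} it is enough to do so at the points $(\rho\be_1,\rho\be_2)$, $\rho>0$. Every tangent vector at such a point is the derivative at $z=0$ of a curve $(x(z),\xi(z)+kz\,x(z))$, where
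$$
x(z)=\rho\,(1+az,\ wz,\ pz),\qquad \xi(z)=\rho\,(0,\ 1+bz,\ qz),
$$
with $a,b,k,w\in\C$ and $p,q\in\C^{m-2}$. The term with $k$ adds the harmonic function $\re(kz)$ to $U_y$, so we may take $k=0$. We have
\begin{align*}
\rho^{-2}\langle\xi,x\rangle&=\bar w\bar z+\big(b\bar w+\langle q,p\rangle\big)|z|^2,\\
\rho^{-2}|x|^2&=|1+az|^2+\big(|w|^2+|p|^2\big)|z|^2,\\
\rho^{-4}|x\wedge\xi|^2&=|1+az|^2|1+bz|^2+\big(|p|^2+|q|^2\big)|z|^2+O(|z|^3).
\end{align*}
Put $\beta=(b-a)/2$, $s=\log|x|^2$ and $E=|x\wedge\xi|/|x|^2$. At $z=0$ we get $E=1$ and
\begin{gather*}
\partial s=a,\qquad\partial\bar\partial s=|w|^2+|p|^2,\\
\partial E=\beta,\qquad\partial\bar\partial E=|\beta|^2-|w|^2+\tfrac12\big(|q|^2-|p|^2\big),\\
\partial\bar\partial\,\frac{\langle\xi,x\rangle}{|x|^2}=2\beta\bar w+\langle q,p\rangle .
\end{gather*}
Therefore, at $z=0$,
\begin{align*}
\partial\bar\partial\,U_y(x,\xi)
={}&\Big[y|\beta|^2+(y'-y)|w|^2+y''|a|^2+2\re(\beta\bar w)+2y'\re(\beta\bar a)\Big]\\
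&+\frac12\Big[y|q|^2+(2y'-y)|p|^2+2\re\langle q,p\rangle\Big].
\end{align*}
The first bracket is the Hermitian form of $M$ in the free variables $(\beta,w,a)$, so the condition is necessary. If it holds, the upper left $2\times2$ block of $M$ gives
\begin{equation}\label{minor}
y'>y>0,\qquad yy'\ge1+y^2 .
\end{equation}
Then $y(2y'-y)\ge1$, and the second bracket is nonnegative as well.
\end{proof}

The equation $\det M=0$ has a first integral. Where $y'\ne0$, set
\begin{equation}\label{kappa}
\kappa=\frac{2yy'-1-y^2}{(y')^2}.
\end{equation}
Since $\det M=y''(yy'-1-y^2)-(y')^2(y'-y)$, differentiation gives
\begin{equation}\label{dkappa}
\kappa'=-\frac{2\det M}{(y')^3}.
\end{equation}
The relevant solutions are described by the two functions
$$
S(\tau,t)=\log(\cosh t+\tau\sinh t)-\tau t,\qquad
Y(\tau,t)=\frac{\sqrt{1-\tau^2}}{\tau}\cosh t,
$$
defined for $0<\tau<1$ and $t\ge0$. We have
\begin{equation}\label{dS}
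\frac{\partial S}{\partial t}=\frac{(1-\tau^2)\sinh t}{\cosh t+\tau\sinh t},\qquad
\frac{\partial S}{\partial\tau}=\frac{\sinh t}{\cosh t+\tau\sinh t}-t,
\end{equation}
and $S(\tau,\cdot)$ increases from $0$ to $\infty$. If $\theta$ is given by \eqref{theta}, then
\begin{equation}\label{endpoint}
S(1/\theta,\theta)=2\log\frac1\delta,\qquad
Y(1/\theta,\theta)=\sqrt{\theta^2-1}\,\cosh\theta=\sqrt{C(\delta)^2-1}.
\end{equation}
Both expressions in \eqref{endpoint} are increasing functions of $\theta$.

\subsection{The upper estimate}

\begin{prop}\label{upper}
For $2\le m\le\infty$ and $0<\delta<1$, one has $C_m(\delta)\le C(\delta)$.
\end{prop}

\begin{proof}
Let $\tau=1/\theta$, and define a smooth function $y$ on $J=(2\log\delta,\infty)$ by
$$
s=2\log\delta+S(\tau,t),\qquad y(s)=Y(\tau,t),\qquad t>0 .
$$
By \eqref{endpoint}, $1+y(0)^2=C(\delta)^2$. Using \eqref{dS} we find
$$
y'=\frac{\cosh t+\tau\sinh t}{\tau\sqrt{1-\tau^2}},\qquad
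1+y^2=\frac{\cosh^2t-\tau^2\sinh^2t}{\tau^2},
$$
and hence
$$
yy'-1-y^2=\frac{(\cosh t+\tau\sinh t)\sinh t}{\tau}>0,\qquad \kappa=1-\tau^2 .
$$
Thus the upper left $2\times2$ block of $M$ is positive definite, and $\det M=0$ by \eqref{dkappa}. So $M$ is positive semidefinite, and $U_y$ is plurisubharmonic by Lemma \ref{levi}. Moreover, the derivative of $e^{-s}(1+y^2)$ is $e^{-s}\kappa\,(y')^2>0$, so that
\begin{equation}\label{mono}
e^{-s}\big(1+y(s)^2\big)\le C(\delta)^2,\qquad 2\log\delta<s\le0 .
\end{equation}

Assume first that $m<\infty$, that $f$ is holomorphic near $\overline\D$, and that $\delta<|f|\le1$ on $\overline\D$. On $L^1(\T,\C^m)$, regarded as a real space, the functional
$$
\Phi(\xi)=\int_{\T}U_y(f,\xi)\,d\sigma
$$
is sublinear and bounded by a multiple of the norm. Let $\mathcal P_0$ be the space of $\C^m$-valued holomorphic polynomials vanishing at $0$. For $\xi\in\mathcal P_0$, subharmonicity gives
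$$
\Phi(\xi)\ge U_y(f(0),0)=0 .
$$
By the Hahn--Banach theorem, there is a real linear functional $\Lambda\le\Phi$ that vanishes on $\mathcal P_0$. It has the form $\Lambda(\xi)=\re\int_\T\xi\cdot g\,d\sigma$ with $g\in L^\infty(\T,\C^m)$, and $g\in H^\infty(\C^m)$ because $\Lambda$ vanishes on $\mathcal P_0$.

Now apply $\Lambda\le\Phi$ to indicator functions multiplied by vectors from a countable dense set. For almost every $\zeta\in\T$ we obtain
$$
\re(\xi\cdot g(\zeta))\le U_y(f(\zeta),\xi)\qquad\text{for all }\xi\in\C^m .
$$
A compact convex set is determined by its support function. So \eqref{support} shows that $f\cdot g=1$ and $|f|^2|g|^2\le1+y(\log|f|^2)^2$ almost everywhere on $\T$. By \eqref{mono} and the maximum principle, $f\cdot g=1$ and $|g|\le C(\delta)$ on $\D$.

For the general case, take $\delta_j\uparrow\delta$ with $\delta_j<\delta$, and $\rho_j\uparrow1$ with $\rho_j<1$. Let $f^{(j)}(z)=f(\rho_jz)$ if $m<\infty$. If $m=\infty$, keep only the first $N_j$ coordinates of $f(\rho_jz)$, where $N_j\ge j$ is so large that $|f^{(j)}|>\delta_j$ on $\overline\D$; this is possible by Dini's theorem. We obtain $g^{(j)}$ with $f^{(j)}\cdot g^{(j)}=1$ and $|g^{(j)}|\le C(\delta_j)$. Along a subsequence, each coordinate of $g^{(j)}$ converges locally uniformly, and the limit $g$ satisfies $|g|\le C(\delta)$. At each point of $\D$ we have $f^{(j)}\to f$ in norm and $g^{(j)}\to g$ weakly. Hence $f\cdot g=1$.
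\end{proof}

\subsection{A key lemma}
All our lower estimates come from the next result, in which no regularity of $y$ is assumed. Part (b) will be used in Section 4.

\begin{lemma}\label{key}
Let $m=2$, $0<\delta<1$, $s_0=2\log\delta$ and $J=(s_0,0)$. Let $y:J\to\R$ be such that $U_y$ is plurisubharmonic on $\Omega_J$. Then:
\begin{itemize}
\item[(a)] $\sup_Jy\ge\sqrt{C(\delta)^2-1}$.
\item[(b)] The function $r(s)=e^{-s}y(s)$ is nonnegative, and
$$
r(s+1)-r(s)\ge\tfrac12\,e^{-s_0},\qquad s_0+1\le s<-1 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
The function $y(2\re z)=U_y(e^z\be_1,e^z\be_2)$ is subharmonic, so $y$ is convex and therefore continuous. Also,
$$
U_{y(\cdot+c)}(x,\xi)=U_y(e^{c/2}x,e^{c/2}\xi),
$$
and $U_y$ depends affinely on $y$. Let $y_\e$ be the convolution of $y$ with a smooth probability density supported in $(-\e,\e)$. It follows that $U_{y_\e}$ is plurisubharmonic over $J_\e=(s_0+\e,-\e)$. Furthermore, $y_\e\to y$ pointwise and $\sup y_\e\le\sup y$. In the computations below we write $y$ for $y_\e$. By Lemma \ref{levi}, $M$ is positive semidefinite on $J_\e$, and \eqref{minor} holds.

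\smallskip
\emph{Part (a).} Let $\kappa$ be as in \eqref{kappa}. Then $\kappa>0$ by \eqref{minor}, and
$$
1-\kappa=\frac{(y'-y)^2+1}{(y')^2}>0 .
$$
By \eqref{dkappa}, $\kappa$ is nonincreasing. The number $y'$ is a root of $\kappa X^2-2yX+1+y^2=0$. It is the larger root, because $\kappa y'-y=(yy'-1-y^2)/y'\ge0$. Thus
\begin{equation}\label{root}
y'=\frac{y+\sqrt{y^2-\kappa(1+y^2)}}{\kappa}.
\end{equation}
Fix $s_1<s_2$ in $J_\e$, and define $\tau_1\in(0,1)$ by $\kappa(s_1)=1-\tau_1^2$. The quantity
$$
y^2-\kappa(s_1)(1+y^2)=\tau_1^2y^2-(1-\tau_1^2)
$$
is nonnegative at $s_1$. Since $y$ increases, it is nonnegative on $[s_1,s_2]$. The right side of \eqref{root} is a decreasing function of $\kappa$, so
$$
y'\ge\frac{y+\sqrt{\tau_1^2y^2-(1-\tau_1^2)}}{1-\tau_1^2}\qquad\text{on }[s_1,s_2].
$$
Write $y(s_i)=Y(\tau_1,t_i)$, with $0\le t_1<t_2$. The substitution $v=Y(\tau_1,t)$ and \eqref{dS} give
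\begin{equation}\label{length}
s_2-s_1\le\int_{y(s_1)}^{y(s_2)}\frac{(1-\tau_1^2)\,dv}{v+\sqrt{\tau_1^2v^2-(1-\tau_1^2)}}
=\int_{t_1}^{t_2}\frac{\partial S}{\partial t}(\tau_1,t)\,dt\le S(\tau_1,t_2).
\end{equation}

We now maximize $S$ on the curve $Y(\tau,t)=y(s_2)$, which contains $(\tau_1,t_2)$. This curve is the graph of
$$
\tau(t)=\frac{\cosh t}{\sqrt{y(s_2)^2+\cosh^2t}},\qquad t\ge0,
$$
and $\tau'=\tau(1-\tau^2)\tanh t$. From \eqref{dS} we obtain
$$
\frac{d}{dt}S(\tau(t),t)=(1-\tau^2)(1-t\tau)\tanh t .
$$
As $t\,\tau(t)$ increases from $0$ to $\infty$, the maximum is attained at the point $t=\vartheta>1$ where $\tau(\vartheta)=1/\vartheta$. With \eqref{length}, this gives
$$
s_2-s_1\le S(1/\vartheta,\vartheta),\qquad y(s_2)=Y(1/\vartheta,\vartheta).
$$
Define $\delta_1$ by $s_2-s_1=2\log(1/\delta_1)$. By \eqref{endpoint} and the monotonicity noted after it,
$$
y(s_2)\ge\sqrt{C(\delta_1)^2-1}.
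$$
If $\e$ is small and $s_1,s_2$ are near the endpoints of $J_\e$, then $\delta_1$ is as close to $\delta$ as we wish. This proves (a).

\smallskip
\emph{Part (b).} We have $r'=e^{-s}(y'-y)$ and $r''=e^{-s}(y''-2y'+y)$. By \eqref{minor}, $r>0$ and $r'>0$. On the vectors $(\beta,w,a)=(-a,w,a)$, the form of $M$ equals
$$
e^sr''|a|^2-2\re(a\bar w)+e^sr'|w|^2 .
$$
Since this is nonnegative, $r'r''\ge e^{-2s}$. Integrating, for $s\ge s_0+1$ in $J_\e$ and small $\e$ we get
$$
r'(s)^2\ge e^{-2(s_0+\e)}-e^{-2s}\ge e^{-2s_0}\big(e^{-2\e}-e^{-2}\big)\ge\tfrac14\,e^{-2s_0}.
$$
Integrate $r'$ over $[s,s+1]$ and let $\e\to0$ to obtain (b).
\end{proof}

\subsection{Proof of Theorem \ref{corona}}
Adding zero coordinates to the data shows that $C_m(\delta)\ge C_2(\delta)$. In view of Proposition \ref{upper}, it remains to prove that $C_2(\delta)\ge C(\delta)$. Since $|f|\le1$, this is contained in the following statement.

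\begin{prop}\label{lower}
Let $A\ge1$. Suppose that for every $f\in\OD(\overline\D,\C^2)$ with $\delta<|f|<1$ on $\overline\D$ there is $g\in H^\infty(\C^2)$ with $f\cdot g=1$ and $|f|\,|g|\le A$ almost everywhere on $\T$. Then $A\ge C(\delta)$.
\end{prop}

\begin{proof}
Let $J=(2\log\delta,0)$ and $c=\sqrt{A^2-1}$. Let $u=U_c$ be the function on $\Omega_J$ associated with the constant $c$. Given $(f,\xi)\in\OD(\overline\D,\Omega_J)$, choose $g$ as in the hypothesis. Then $|g|\le A/\delta$ on $\D$, and \eqref{support} gives
$$
\int_{\T}u(f,\xi)\,d\sigma\ge\re\int_{\T}\xi\cdot g\,d\sigma=\re\big(\xi(0)\cdot g(0)\big)\ge-\frac A\delta\,|\xi(0)| .
$$
Hence the envelope $\widehat u$ is finite everywhere, and it is plurisubharmonic by Theorem \ref{TA}.

The three changes of variables in \eqref{sym} are complex linear bijections of $\Omega_J$, so they permute $\OD(\overline\D,\Omega_J)$. It follows that $\widehat u$ inherits \eqref{sym} from $u$. Therefore $\widehat u=U_y$ for some $y:J\to\R$, and $y\le c$ because $\widehat u\le u$. By Lemma \ref{key}(a), $c\ge\sqrt{C(\delta)^2-1}$, that is, $A\ge C(\delta)$.
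\end{proof}

\subsection{Proof of Theorem \ref{matrix}}
The second assertion follows from the first one and Theorem \ref{TC}. For the first one we may assume that $m=d+1$, since zero columns can be added. Put $A=C_{d,d+1}(\delta)$, which we may assume finite.

Let $\Omega$ be the set of pairs $(X,\xi)$, where $X$ is a $d\times(d+1)$ matrix with $\delta^2I<XX^*<I$ and $\xi\in\C^{d+1}$ is a row vector. Put $X^+=X^*(XX^*)^{-1}$. Let $D(X,\xi)$ be the determinant of the square matrix obtained by adding the row $\xi$ below $X$, and define
$$
u(X,\xi)=\re(\xi X^+\be_1)+A\,\frac{|D(X,\xi)|}{\sqrt{\det XX^*}} .
$$
The last quotient is the distance from $\xi$ to the row space of $X$. If $Xg=\be_1$ and $|g|\le A$, then $g-X^+\be_1$ is the orthogonal projection of $g$ onto $\ker X$, and so $\re(\xi g)\le u(X,\xi)$.

Given $(F,\xi)\in\OD(\overline\D,\Omega)$, let $g$ be the first column of a holomorphic right inverse of $F$ with norm at most $A$. As before, we get $\int_\T u(F,\xi)\,d\sigma\ge-A|\xi(0)|$. Thus $\widehat u$ is finite and plurisubharmonic.

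The function $u$ is invariant under $(X,\xi)\mapsto(XV,\xi V)$ for unitary $V$, and it is positively homogeneous in $\xi$. It increases by $\re k_1$ when $\xi$ is replaced by $\xi+kX$, where $k=(k_1,\dots,k_d)$. The envelope has the same three properties. Write $\xi=(\xi X^+)X+\xi^\perp$. There is a unitary $V$ with $XV=((XX^*)^{1/2},0)$ and $\xi^\perp V=(0,\dots,0,|\xi^\perp|)$. It follows that
$$
\widehat u(X,\xi)=\re(\xi X^+\be_1)+B(XX^*)\,|D(X,\xi)|
$$
for a real function $B$ satisfying $B(Q)\le A/\sqrt{\det Q}$.

Let $Q$ be diagonal, with entries in $(\delta^2,1)$. Take $X(z)=(Q^{1/2},z\be_j)$ and $\xi=(0,\dots,0,1)$. Then
$$
\widehat u(X(z),\xi)+\widehat u(X(z),-\xi)=2\sqrt{\det Q}\;B\big(Q+|z|^2\be_j\be_j^*\big)
$$
is a radial subharmonic function on the disk $|z|^2<1-Q_{jj}$, so it is nondecreasing in $|z|$. Thus $B(Q)$ is nondecreasing in each diagonal entry. Letting the entries increase to $1$, we see that $B(Q)\le A$ for all such $Q$.

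Finally, fix $\lambda\in(\delta,1)$ and restrict $\widehat u$ to the pairs
$$
X=\begin{pmatrix}x&0\\0&\lambda I_{d-1}\end{pmatrix},\qquad\xi=(\xi',0),\qquad x,\xi'\in\C^2,\quad\delta<|x|<1 .
$$
The restriction is plurisubharmonic and equals $U_y(x,\xi')$, where
$$
y(s)=e^s\lambda^{d-1}B\big(\operatorname{diag}(e^s,\lambda^2,\dots,\lambda^2)\big)\le A\lambda^{d-1}.
$$
Lemma \ref{key}(a) gives $A\lambda^{d-1}\ge\sqrt{C(\delta)^2-1}$. Letting $\lambda\to\delta$ finishes the proof.

\section{The problem of ideals}

Admissibility carries no bound on the solutions, so we first show that a uniform bound is automatic.

\begin{lemma}\label{uniform}
Let $\Omega\subset\C^2\times\C$ be a connected open set. Suppose that for every holomorphic map $(f,h):\D\to\Omega$ there is $g\in H^\infty(\C^2)$ with $f\cdot g=h$. Then there is $A<\infty$ such that, for every $(f,h)\in\OD(\overline\D,\Omega)$, one can choose $g$ with $|g|\le A$.
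\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of holomorphic maps from $\D$ to $\Omega$, with the topology of locally uniform convergence. It is a $G_\delta$ subset of a Fr\'echet space, hence a Baire space. Let $\mathcal X_A$ consist of the maps in $\mathcal X$ for which there is a solution with $|g|\le A$. This set is closed in $\mathcal X$ by Montel's theorem, and it is invariant under composition with automorphisms of $\D$. By Baire's theorem, some $\mathcal X_A$ contains a nonempty open subset $\mathcal U$ of $\mathcal X$. Dilating an element of $\mathcal U$, we find $F_0\in\mathcal U\cap\OD(\overline\D,\Omega)$.

Let $F\in\OD(\overline\D,\Omega)$. Choose a polynomial map $\lambda:\C\to\C^3$ with $\lambda([0,1])\subset\Omega$, $\lambda(0)=F_0(1)$ and $\lambda(1)=F(-1)$. For small $\e>0$ put
$$
\chi_\e(z)=\frac{\log(1+\e-z)}{\log\e},\qquad F_1=F_0+\lambda\circ\chi_\e-\lambda(0).
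$$
Then $\chi_\e(1)=1$. As $\e\to0$, the distance from $\chi_\e(z)$ to $[0,1]$ tends to $0$ uniformly on $\overline\D$, and $\chi_\e\to0$ uniformly outside each neighborhood of $1$. On a fixed small neighborhood of $1$, the difference $F_0-\lambda(0)$ is small, so $F_1$ is close to the compact set $\lambda([0,1])$. On the rest of $\overline\D$, the map $F_1$ is close to $F_0$. We can therefore fix $\e$ so that $F_1\in\mathcal U\cap\OD(\overline\D,\Omega)$. Note that $F_1(1)=F(-1)$.

For $0<t<1$ put
$$
\gamma_t(z)=\frac{z+t}{1+tz},\qquad G_t=F_1+F\circ\gamma_t^{-1}-F(-1).
$$
As $t\to1$, we have $\gamma_t^{-1}\to-1$ uniformly on $\overline\D$ outside each neighborhood of $1$. Thus $G_t$ is close to $F\circ\gamma_t^{-1}$ on a small neighborhood of $1$, and close to $F_1$ elsewhere. Hence $G_t\in\mathcal U$ for $t$ near $1$, and so $G_t\circ\gamma_t\in\mathcal X_A$. Since
$$
G_t\circ\gamma_t=F+F_1\circ\gamma_t-F_1(1)\longrightarrow F
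$$
locally uniformly on $\D$, we conclude that $F\in\mathcal X_A$.
\end{proof}

\subsection{Proof of Theorem \ref{ideals}}
\subsubsection{\textbf{(ii) implies (i)}}
If (ii) holds, then $\p(0)=0$, and the function $\psi(s)=\p^*(e^{-s/2})$ is bounded, nonincreasing and integrable on $[0,\infty)$. Since $\p(t)\le t^2\psi(\log t^{-2})$, Theorem \ref{TB} applies.

\subsubsection{\textbf{(i) implies (ii)}}
An $m$-admissible function is $2$-admissible, so let $m=2$. If $\p$ vanishes at some positive point, then (ii) is clear, and we assume that it does not. For $j\ge1$ put
$$
\rho_j=e^{-j/2},\qquad\eta_j=\tfrac12\,\p(\rho_j),\qquad\mu_j=e^j\eta_j .
$$
For $\rho_{j+1}<r\le\rho_j$ we have $\p(r)/r^2\le2e\mu_j$. Hence $\p^*(\rho_k)\le2e\sup_{j\ge k}\mu_j$, and it is enough to prove that
\begin{equation}\label{goal}
\sum_{k=3}^\infty\ \sup_{j\ge k}\mu_j<\infty .
\end{equation}

Consider the connected open set
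$$
\Omega=\bigcup_{j\ge1}\big\{(x,\eta)\in\C^2\times\C:\ \rho_j<|x|<1,\ |\eta|<\p(\rho_j)\big\}.
$$
On $\Omega$ we have $|\eta|\le\p(|x|)$, so Lemma \ref{uniform} provides a constant $A$. On $\Omega\times\C^2$ define
$$
u(x,\eta,\xi)=\frac{\re\big(\eta\langle\xi,x\rangle\big)}{|x|^2}+A\,\frac{|x\wedge\xi|}{|x|}.
$$
If $x\cdot g=\eta$ and $|g|\le A$, then $g=\eta\bar x/|x|^2+g_0$ with $x\cdot g_0=0$ and $|g_0|\le A$. Hence $\re(\xi\cdot g)\le u(x,\eta,\xi)$. As in Proposition \ref{lower}, it follows that $\widehat u(x,\eta,\xi)\ge-A|\xi|$, and $\widehat u$ is plurisubharmonic. Put
$$
R(s,\eta)=\widehat u\big(e^{s/2}\be_1,\eta,e^{-s/2}\be_2\big).
$$
Since $\widehat u\le u$, we have $R(s,\eta)\le Ae^{-s/2}$. We need two more properties of $R$.

First, $u$ is invariant under $(x,\eta,\xi)\mapsto(Vx,\eta,V\xi)$ for unitary $V$, and under $(x,\eta,\xi)\mapsto(x,\zeta\eta,\bar\zeta\xi)$ for $\zeta\in\T$. The same is then true of $\widehat u$. So, for fixed $s$, the function $R(s,\cdot)$ is radial and subharmonic on a disk centered at $0$. Therefore
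\begin{equation}\label{R1}
R(s,\eta)\ \text{ is nondecreasing in }|\eta| .
\end{equation}

Second, $\widehat u$ is positively homogeneous in $\xi$. If an analytic disk $(f,h,\xi)$ is replaced by $(f,h,\xi+kf)$, the integral of $u$ increases by $\re\int_\T kh\,d\sigma=\re(kh(0))$. Consequently, the plurisubharmonic function $\widehat u(x,\eta_j,\xi)/\eta_j$ satisfies \eqref{sym} on $\Omega_{(-j,0)}$. By \eqref{profile} it equals $U_y$ with $y(s)=e^sR(s,\eta_j)/\eta_j$. Lemma \ref{key}(b) now gives $R(s,\eta_j)\ge0$ for $-j<s<0$, and
\begin{equation}\label{R2}
R(s+1,\eta_j)-R(s,\eta_j)\ge\tfrac12\,\mu_j,\qquad1-j\le s<-1 .
\end{equation}

Fix $N\ge3$. For $2\le k\le N$, let $j(k)$ be the largest index at which $\mu_j$ attains its maximum over $k\le j\le N$, and put
$$
R_k=R\big(1-k,\eta_{j(k)}\big).
$$
For $k\ge3$, the index $j(k-1)$ is either $k-1$ or $j(k)$, so that $\eta_{j(k-1)}\ge\eta_{j(k)}$. By \eqref{R1} and \eqref{R2},
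$$
R_{k-1}\ge R\big(2-k,\eta_{j(k)}\big)\ge R_k+\tfrac12\,\mu_{j(k)} .
$$
Adding these inequalities, we obtain
$$
\sum_{k=3}^N\ \max_{k\le j\le N}\mu_j\le2(R_2-R_N)\le2A\sqrt e .
$$
Letting $N\to\infty$ gives \eqref{goal}, and the theorem follows.

\section{Applications}

\subsection{Toeplitz operators on Hardy and weighted Bergman spaces}
Let $\Bn$ be the unit ball of $\C^n$, $n\ge1$. For $\alpha>-1$, let $v_\alpha$ be the probability measure on $\Bn$ with density proportional to $(1-|z|^2)^\alpha$. Let $A^p_\alpha$ be the space of holomorphic functions in $L^p(v_\alpha)$. We write $A^p_{-1}$ for the Hardy space $H^p(\Bn)$, and we use $\sigma$ also for the normalized measure on the sphere.

Let $K_\alpha=K_\alpha(n,p,\delta)\le\infty$ be the least constant with the following property. For every holomorphic $f:\Bn\to\C^2$ with $\delta\le|f|\le1$ and every $h\in A^p_\alpha$, there is a holomorphic $g:\Bn\to\C^2$ with
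$$
f\cdot g=h,\qquad\big\||g|\big\|_{A^p_\alpha}\le K_\alpha\|h\|_{A^p_\alpha}.
$$

\begin{thm}\label{division}
Let $1\le p<\infty$ and $0<\delta<1$.
\begin{itemize}
\item[(a)] For every $n\ge1$, one has $\liminf_{\alpha\to-1^+}K_\alpha\ge K_{-1}\ge C(\delta)$.
\item[(b)] If $n=1$, then $\sup_{\alpha>-1}K_\alpha=K_{-1}=C(\delta)$.
\end{itemize}
\end{thm}

\begin{proof}
If $n=1$, multiplying the solution given by Theorem \ref{corona} by $h$ shows that $K_\alpha\le C(\delta)$ for all $\alpha\ge-1$. So (b) follows from (a).

Suppose that $K_{\alpha_j}\le K<\infty$ along a sequence $\alpha_j\downarrow-1$. Given $f$ and $h\in H^p(\Bn)$, let $g_j$ be a corresponding solution in $A^p_{\alpha_j}$. Integral means increase with the radius, so for $0<\rho<1$,
$$
v_{\alpha_j}\big(\{|z|>\rho\}\big)\int_{\partial\Bn}|g_j(\rho\zeta)|^p\,d\sigma(\zeta)\le K^p\|h\|^p_{A^p_{\alpha_j}}\le K^p\|h\|_{H^p}^p .
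$$
The first factor tends to $1$. Hence a subsequence of $g_j$ converges locally uniformly to a solution of $H^p$ norm at most $K\|h\|_{H^p}$. This proves the first inequality in (a).

For the second one, assume that $K=K_{-1}(n,p,\delta)$ is finite, and let $f\in\OD(\overline\D,\C^2)$ satisfy $\delta<|f|<1$. By \cite{Al,Low} there is an inner function $\Theta$ on $\Bn$ with $\Theta(0)=0$. Its boundary values carry the measure $\sigma$ of the sphere to the measure $\sigma$ of $\T$. Let $\mathcal E$ be the conditional expectation defined by
$$
\int_\T(\mathcal EG)\,\phi\,d\sigma=\int_{\partial\Bn}G\,(\phi\circ\Theta)\,d\sigma,\qquad\phi\in L^\infty(\T).
$$
It is a contraction on scalar and vector valued $L^p$. Taking $\phi(\zeta)=\zeta^k$ with $k\ge1$ shows that it maps $H^p(\Bn)$ into $H^p(\D)$. For $h\in H^\infty(\D)$, solve $(f\circ\Theta)\cdot G=h\circ\Theta$ in $H^p(\Bn)$ and put $g=\mathcal EG$. Then $f\cdot g=h$ and $\||g|\|_{H^p}\le K\|h\|_{H^p}$.

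Now let $k\in L^\infty(\T)$, $\xi\in\mathcal P_0$ and $\e>0$. Put $w=|kf+\xi|+\e$, and apply the above to the outer function $h$ with $|h|^p=w$ on $\T$. Since $g/h\in H^1$ and $f\cdot(g/h)=1$, H\"older's inequality gives
$$
\left|\int_\T k\,d\sigma\right|=\left|\int_\T(kf+\xi)\cdot\frac gh\,d\sigma\right|\le\int_\T w^{1-1/p}|g|\,d\sigma\le K\int_\T w\,d\sigma .
$$
Letting $\e\to0$, we see that $kf+\xi\mapsto\int_\T k\,d\sigma$ is a well defined functional of norm at most $K$ on a subspace of $L^1(\T,\C^2)$. A Hahn--Banach extension is given by a function $g_0$ with $|g_0|\le K$. This function annihilates $\mathcal P_0$, so it lies in $H^\infty(\C^2)$, and it satisfies $f\cdot g_0=1$. By Proposition \ref{lower}, $K\ge C(\delta)$.
\end{proof}

Let $T_\phi$ denote the Toeplitz operator with symbol $\phi$ on $A^2_\alpha$. A row of Hilbert space operators $(T_1,T_2)$ has a right inverse of norm at most $K$ exactly when $T_1T_1^*+T_2T_2^*\ge K^{-2}I$. So the case $p=2$ can be stated as follows.

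\begin{cor}
If $f=(f_1,f_2)$ is holomorphic on $\D$ and $\delta\le|f|\le1$, then
$$
T_{f_1}T_{\bar f_1}+T_{f_2}T_{\bar f_2}\ge C(\delta)^{-2}I
$$
on $A^2_\alpha$ for every $\alpha\ge-1$. In no dimension $n\ge1$ can such an inequality hold with a larger constant, for all such $f$ on $\Bn$, either on $H^2(\Bn)$ or on all the spaces $A^2_\alpha$, $\alpha>-1$, at once.
\end{cor}

We do not claim that the constant $C(\delta)^{-2}$ itself is valid when $n\ge2$.

\subsection{Hankel operators}\label{hankel-sec}
For $b\in H^2(\D)$, let $H_{\bar b}$ be the Hankel operator that sends a polynomial $h$ to the projection of $\bar bh$ onto $L^2(\T)\ominus H^2$. By Nehari's theorem, $\|H_{\bar b}\|$ is the minimum of $\|\bar b-k\|_{L^\infty(\T)}$ over $k\in H^2$. If $k_z$ are the normalized reproducing kernels of $H^2$, then $\sup_z\|H_{\bar b}k_z\|=\|b\|_G$. Bonsall \cite{Bon} showed that $\|H_{\bar b}\|\lesssim\|b\|_G$, and Treil \cite{T15} obtained the constant $2\sqrt e$. The best constant is determined by the behavior of $C(\delta)$ near $\delta=1$.

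\begin{thm}
For every $b\in H^2$,
$$
\|H_{\bar b}\|\le\sqrt{1+e^2}\ \sup_{z\in\D}\|H_{\bar b}k_z\|,
$$
and the constant $\sqrt{1+e^2}$ is best possible.
\end{thm}

\begin{proof}
As $\delta\to1$, equation \eqref{theta} gives $(\theta-1)\cosh1\sim e(1-\delta^2)$. By \eqref{endpoint},
\begin{equation}\label{nearone}
C(\delta)^2-1\sim2(\theta-1)\cosh^21\sim(1+e^2)(1-\delta^2).
\end{equation}

A dilation of $b$ is an average of rotations of $b$, so dilation does not increase the Garsia norm. It is therefore enough to prove the inequality when $b$ is nonconstant and holomorphic near $\overline\D$. For small $\e>0$, let $a_\e$ be the outer function with $|a_\e|^2=1-\e^2|b|^2$ on $\T$, and let $f=(a_\e,\e b)$. Then $|f|=1$ on $\T$, and uniformly on $\D$,
$$
|f|^2=1-\e^2\big(P[|b|^2]-|b|^2\big)+O(\e^4).
$$
Thus $\delta=\inf_\D|f|$ satisfies $1-\delta^2\sim\e^2\|b\|_G^2$. Let $g=(g_1,g_2)$ be the solution given by Theorem \ref{corona}. On $\T$ we have
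$$
|\e\bar b-g_2|^2\le|\bar f-g|^2=|g|^2-1\le C(\delta)^2-1 .
$$
Divide by $\e^2$, let $\e\to0$ and use \eqref{nearone}. This gives $\|H_{\bar b}\|^2\le(1+e^2)\|b\|_G^2$.

Conversely, suppose that $\|H_{\bar b}\|\le K\|b\|_G$ for all $b$. Let $\e=1-\delta^2\le1/2$, and let $f\in\OD(\overline\D,\C^2)$ satisfy $\delta<|f|<1$. Then $\|f\|_G^2\le\e$. Put $W=f_1f_2'-f_2f_1'$, and let $b$ be a primitive of $W$. Since $|W|\le|f'|$, formula \eqref{green} gives $\|b\|_G^2\le\e$. So there is $k\in H^\infty$ with $|\bar b-k|\le K\sqrt\e$ on $\T$.

The function $\omega=\overline W(|f|^{-4}-1)$ satisfies $|\omega|\lesssim\e|f'|$ and $|\partial\omega|\lesssim|f'|^2$. The Carleson norm of $|f'|^2\log(1/|z|)\,dA$ is $O(\e)$. Hence Lemma \ref{LD} gives $v_1$ with $\bar\partial v_1=\omega$ and $|v_1|\lesssim\e$ on $\T$. Put
$$
v=\bar b-k+v_1,\qquad g=\frac{\bar f}{|f|^2}+v\,(f_2,-f_1).
$$
Then $\bar\partial v=\overline W/|f|^4$, while $\bar\partial(\bar f/|f|^2)=-(f_2,-f_1)\,\overline W/|f|^4$. So $g\in H^\infty(\C^2)$ and $f\cdot g=1$. On $\T$,
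$$
|f|^2|g|^2=1+|f|^4|v|^2\le1+\big(K\sqrt\e+O(\e)\big)^2,
$$
with an implied constant independent of $f$. Proposition \ref{lower} gives
$$
C(\delta)^2-1\le\big(K\sqrt\e+O(\e)\big)^2 .
$$
Letting $\e\to0$ and using \eqref{nearone}, we obtain $K^2\ge1+e^2$.
\end{proof}

\end{document}
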